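# The Boltzmann equation for ballistic annihilation is valid for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Poisson gas of balls in $\mathbb R^d$, $d\ge3$, which move freely and annihilate in pairs on contact. For isotropic velocity distributions such as the Maxwellian, and for every sufficiently small *fixed* density, we prove that the Boltzmann equation describes the gas for all times, with uniformly small *relative* error. The density is asymptotic to a constant times $t^{-\xi}$, and the rescaled velocity distribution converges. The exponent and the limiting profile are exactly those of the Boltzmann equation. This confirms, in this regime, a prediction of Krapivsky–Sire and Piasecki–Trizac–Droz. We also construct the self-similar solution of the Boltzmann equation and prove convergence to it.

## 1. Introduction

### 1.1 The problem and previous results

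Consider hard spheres which annihilate with probability $\alpha$ when they meet, and otherwise collide elastically. Lods, Nota and Pezzotti [13] asked for a derivation of the corresponding Boltzmann equation from a physically grounded particle model. They obtained it from a stochastic Kac model, for bounded collision frequencies and compact time intervals. As obstacles for hard spheres, they identified the loss of mass and its unknown rate.

We treat the original model of ballistic annihilation, $\alpha=1$, with its true deterministic dynamics. Its Boltzmann equation is
$$
\partial_t f=-\nu[f]\,f,\qquad \nu[f](v)=\int_{\mathbb R^d}|v-w|f(w)\,dw. \tag{1.1}
$$
Ben-Naim, Redner and Leyvraz [4] predicted that the density decays like $t^{-\xi}$ and the typical speed like $t^{-\gamma}$, with $\xi+\gamma=1$. Dimensional analysis does not determine $\xi$. Krapivsky and Sire [9] and Piasecki, Trizac and Droz [16] argued that, for $d\ge2$, equation (1.1) gives the *exact* exponents of the particle system as $t\to\infty$ at fixed initial density.

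The best rigorous results known to me are the following.

* **Derivation of (1.1).** Matthies and Theil [14] derived (1.1), and its inhomogeneous version, in the Boltzmann–Grad limit on any fixed time interval. Nota, Winter and Lods [15] derived a linear equation with annihilation.
* **Elastic spheres.** Deng, Hani and Ma [5] extended Lanford's theorem [10] to any fixed interval on which the Boltzmann solution is regular. The global theorem of Illner and Pulvirenti [8] concerns a thin cloud dispersing in vacuum.
* **Long-time behaviour of the kinetic equation.** Bagland and Lods [3] and Alonso, Bagland and Lods [1] proved existence, uniqueness and stability of a self-similar profile for small $\alpha$. These results do not cover $\alpha=1$.

None of them describes the particle system as $t\to\infty$ at fixed density, a limit that involves infinitely many mean free times.

### 1.2 Results

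Throughout, $d\ge3$ and $\langle t\rangle=1+t$. Call a measurable function $f_0\ge0$ on $\mathbb R^d$ **admissible** if it is radial and, for some $\beta_0\in(0,1]$,
$$
f_0(0)>0,\qquad |f_0(v)-f_0(0)|\le C|v|^{\beta_0},\qquad \sup_v\,(1+|v|)^kf_0(v)<\infty\quad\text{for all }k.
$$
Let $f$ be the unique solution of (1.1) with $f(0)=f_0$ and $0\le f\le f_0$. It is obtained by Picard iteration of $f=f_0\exp(-\int_0^t\nu[f])$ in $L^1((1+|v|)dv)$.

**Theorem 1.** There are $\gamma\in(0,\frac1{d+1})$ and a positive, radial, log-concave, integrable function $\Phi$, both depending only on $d$, with the following properties. Put $\xi=1-\gamma$ and $\theta=1-(d+1)\gamma$. The functions
$$
F_\lambda(t,v)=\lambda^{-d-1}t^{-\theta}\,\Phi(t^\gamma v/\lambda),\qquad\lambda>0,
$$
solve (1.1) for $t>0$. For every admissible $f_0$ there are $\lambda_0,c,C>0$ such that
$$
|f(t,v)-F_{\lambda_0}(t,v)|\le Ct^{-\theta-c}(1+t^\gamma|v|)^{-d-3}\qquad(t\ge1). \tag{1.2}
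$$
For $d=3$ we have $15/17<\xi\le12/13$.

A condition at $v=0$ is natural, since the exponents are expected to change if $f_0$ vanishes or blows up there [4].

We now define the particle system. Let $0<\varepsilon\le\frac12$, and let $\kappa$ be the volume of the unit ball of $\mathbb R^{d-1}$. Let $\eta$ be a Poisson process on $\mathbb R^d\times\mathbb R^d$ with intensity
$$
\mu(dx\,dv)=(\kappa\varepsilon^{d-1})^{-1}f_0(v)\,dx\,dv .
$$
Its points are the initial centres and velocities of balls of diameter $\varepsilon$. The initial volume fraction is therefore proportional to $\varepsilon$. The balls move freely, and two balls that come into contact both disappear. Two balls that overlap at time $0$ do not react with each other; this convention concerns a fraction $O(\varepsilon)$ of the balls. There is no randomness after time $0$.

Let $S(t,v)$ be the probability that a ball inserted at time $0$ with velocity $v$ is alive at time $t$. Put
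$$
f_\varepsilon(t,v)=f_0(v)S(t,v),\qquad n_\varepsilon(t)=\int f_\varepsilon(t,v)\,dv.
$$
By the Mecke formula, the survivors at time $t$ have intensity $(\kappa\varepsilon^{d-1})^{-1}f_\varepsilon(t,v)\,dx\,dv$.

**Theorem 2 (main result).** For every admissible $f_0$ there are $\varepsilon_0,c,C>0$ such that the following hold for all $\varepsilon\le\varepsilon_0$.

**(a) Validity for all time.**
$$
\sup_{t\ge0}\frac{\|f_\varepsilon(t)-f(t)\|_{L^1}}{\|f(t)\|_{L^1}}\le C\varepsilon^c .
$$

**(b) Exact exponents and profile at fixed density.** There is $\lambda_\varepsilon=\lambda_0+O(\varepsilon^c)$ such that (1.2) holds with $f_\varepsilon,\lambda_\varepsilon$ in place of $f,\lambda_0$. In particular,
$$
n_\varepsilon(t)=\lambda_\varepsilon^{-1}\|\Phi\|_{L^1}\,t^{-\xi}\,\bigl(1+O(t^{-c})\bigr),
$$
and the root-mean-square speed is asymptotic to a positive constant times $t^{-\gamma}$.

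**(c) The Boltzmann collision term becomes exact.** For almost every $t$,
$$
\|\partial_tf_\varepsilon+\nu[f_\varepsilon]f_\varepsilon\|_{L^1}\le C\,(\varepsilon/\langle t\rangle)^c\,\|\nu[f_\varepsilon]f_\varepsilon\|_{L^1}.
$$

**(d) Law of large numbers within a mean free path.** Let $Q$ be a cube of side $\langle t\rangle^\xi$ and let $|\varphi|\le1$. The sum $\kappa\varepsilon^{d-1}|Q|^{-1}\sum\varphi(v_a)$ over the balls $a$ that are alive and centred in $Q$ at time $t$ has mean $\int\varphi f_\varepsilon(t)$. Its variance is at most $C\varepsilon^{d-1}\langle t\rangle^{-(d-2)\xi}n_\varepsilon(t)^2$.

We do not treat $d=2$, large densities, or $0<\alpha<1$.

### 1.3 Method

The collision rate of a tagged particle is an integral over the test trajectories that reach it unobstructed. We show that this integral is concentrated outside an event of superpolynomially small probability. The concentration therefore survives conditioning on the rare event that the tagged particle is alive.

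The concentration comes from the fact that adding one particle changes the set of survivors by at most one particle at any time. This is the familiar alternating path of matching theory, or second-class particle. A multiscale argument bounds the effect of this path using only an upper bound on $f_\varepsilon$. No information on correlations has to be propagated in time. The argument works when $\theta+d/2>2$.

The required upper bound comes from a version of Theorem 1 that tolerates errors, proved by a contraction in Thompson's metric [18]. A continuity argument joins the two parts.

## 2. The kinetic equation

### 2.1 The profile

Let $K(x)$ be the mean of $|x-\omega|$ over $\omega\in\mathbb S^{d-1}$. Let $J(r)$ be $\frac d{d-1}$ times its radial derivative at $|x|=r$. For radial $g$,
$$
\partial_r\nu[g](r)=\tfrac{d-1}d\int J(r/|w|)\,g(w)\,dw. \tag{2.1}
$$
Since $K$ is convex and Lipschitz, $J$ is nondecreasing and bounded. By the divergence theorem, $J(r)/r$ is the mean of $\Delta K/(d-1)$ over the ball of radius $r$. The function $\Delta K/(d-1)$ is the mean of $|x-\omega|^{-1}$ over $\omega$. It is radial, superharmonic and equal to $1$ at the origin. Hence $J(r)/r$ is nonincreasing and tends to $1$ at $0$. In particular $J(r)\asymp r\wedge1$, and
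$$
c\,(r\wedge1)(1\wedge|y|^{-1})\le J(r/|y|)\le C\,(r\wedge1)(1+|y|^{-1}). \tag{2.2}
$$

Let $\mathcal C$ be the set of nondecreasing $G:(0,\infty)\to(0,\infty)$ such that $G(r)/r$ is nonincreasing and at most $1$. Define
$$
\mathcal C(c,C)=\{G\in\mathcal C:\ c(r\wedge1)\le G\le C\},\qquad \mathsf d(G,\tilde G)=\sup_r|\log (G/\tilde G)|,\qquad V_G(y)=\int_0^{|y|}G .
$$
Each $\mathcal C(c,C)$ is complete for $\mathsf d$. For a bounded integrable $p\ge0$ with positive integral, set
$$
H[p](r)=\frac{\int J(r/|y|)\,p(y)\,dy}{\int|y|^{-1}p(y)\,dy}.
$$
Then $H[p]\in\mathcal C$. From (2.2) and $\int|y|^{-1}p\le C\|p\|_\infty+\int(1\wedge|y|^{-1})p$ we obtain:

**(B)** If $p\le A$ everywhere and $p\ge1/A$ on $\{|y|\le1/A\}$, then $H[p]\ge c_A(r\wedge1)$. If also $\int p\le A$, then $H[p]\le C_A(r\wedge1)$.

**Lemma 2.1.** On each $\mathcal C(c,C)$, the map $G\mapsto H[e^{-V_G}]$ is Lipschitz for $\mathsf d$ with a constant $k_0<1$.

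*Proof.* Write $V=V_G$ as a function of the radius. Let $R$ have density proportional to $\rho^{d-2}e^{-V(\rho)}$ on $(0,\infty)$. Then $H[e^{-V}](r)=\mathbb E\psi(R)$, where $\psi(\rho)=\rho J(r/\rho)$. The function $\psi$ is positive and nondecreasing, and $\psi(\rho)/\rho$ is nonincreasing.

For any $\psi$ with these properties, integration by parts gives $\operatorname{Cov}(\psi(R),RG(R))=\mathbb E[R\psi'(R)]$. Therefore
$$
\operatorname{Cov}(\psi(R),V(R))=\mathbb E[R\psi'(R)]-\operatorname{Cov}\bigl(\psi(R),RG(R)-V(R)\bigr).
$$
The first term on the right is at most $\mathbb E\psi(R)$, with equality only if $\psi$ is linear. The function $\rho G-V$ is nondecreasing and nonconstant. So the last covariance is nonnegative, and it is positive if $\psi$ is linear. Thus $\operatorname{Cov}(\psi,V)/\mathbb E\psi<1$.

The pairs $(\psi,G)$ with $\psi(1)=1$ and $G\in\mathcal C(c,C)$ form a compact set for locally uniform convergence. The ratio is continuous on this set by dominated convergence. It is therefore bounded by some $k_0<1$.

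Now join $G$ to $\tilde G$ by $G_u=G^{1-u}\tilde G^u\in\mathcal C(c,C)$, and write $V_u=V_{G_u}$. Both functions $\mathsf d(G,\tilde G)V_u\pm\partial_uV_u$ are nondecreasing, so they have nonnegative covariance with $\psi$. Hence
$$
|\partial_u\log\mathbb E_u\psi|=\frac{|\operatorname{Cov}_u(\psi,\partial_uV_u)|}{\mathbb E_u\psi}\le k_0\,\mathsf d(G,\tilde G).
$$
Integrate over $u\in[0,1]$. ∎

Define $\mathcal T:\mathcal C\to\mathcal C$ by
$$
\mathcal TG(r)=\int_0^\infty2e^{-u}H[e^{-V_G}](re^{-u})\,du=\frac2r\int_0^rH[e^{-V_G}].
$$
Since $e^{-|y|^2/2}\le e^{-V_G}\le1$, (B) gives $\mathcal TG\ge c_0(r\wedge1)$ for all $G\in\mathcal C$. If $G\ge c_0(r\wedge1)$, it also gives $\mathcal TG\le C_0$. By Lemma 2.1, $\mathcal T$ is a strict contraction of $\mathcal C(c_0,C_0)$.

Let $G_*$ be its fixed point, $V_*=V_{G_*}$ and $H_*=H[e^{-V_*}]$. Set
$$
A_0=\tfrac{d-1}{2d}\int|y|^{-1}e^{-V_*},\qquad A_1=\int|y|e^{-V_*},\qquad L=A_1+(d+1)A_0,
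$$
and define
$$
\gamma=A_0/L,\qquad\theta=A_1/L,\qquad\Phi=e^{-V_*}/L .
$$
Then $\nu[\Phi](0)=\theta$, and (2.1) gives $\partial_r\nu[\Phi]=2\gamma H_*=\gamma(rG_*)'$. Thus
$$
\nu[\Phi](y)=\theta+\gamma|y|G_*(|y|), \tag{2.3}
$$
which says precisely that $F_\lambda$ solves (1.1).

**Lemma 2.2.** For $d=3$ we have $15/17<\xi\le12/13$. For all $d\ge3$ we have $\theta+d/2>2$.

*Proof.* Let $Y,Y'$ be independent with density proportional to $\Phi$, and let $R=|Y|$. Integration by parts gives $\mathbb E[RG_*(R)]=d$ and $\mathbb E[R^2G_*(R)]=(d+1)\mathbb ER$. Since $\xi=\theta+d\gamma$, (2.3) yields
$$
\xi/\theta=\mathbb E|Y-Y'|\,/\,\mathbb ER .
$$
Under the size-biased law of $R$, the variables $R$ and $G_*(R)$ are positively correlated. This gives $d\,\mathbb ER^2\le(d+1)(\mathbb ER)^2$. Since $\mathbb E|Y-Y'|\le(2\mathbb ER^2)^{1/2}$, for $d=3$ we get $\xi/\theta\le\sqrt{8/3}<5/3$.

In $\mathbb R^3$, the mean distance between points on concentric spheres of radii $r\ge r'$ is $r+r'^2/(3r)\ge\frac23(r+r')$. So $\xi/\theta\ge4/3$. As $\theta=4\xi-3$, these bounds give $15/17<\xi\le12/13$ and $\theta>9/17>1/2$. For $d\ge4$, use $\theta>0$. ∎

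### 2.2 Convergence in the presence of errors

Put $q=d+3$ and $\varpi_t(v)=1+\langle t\rangle^\gamma|v|$. For a function $g(t,v)$ we consider the bounds
$$
M^{-1}\langle t\rangle^{-\theta}\,\mathbf 1_{\{\langle t\rangle^\gamma|v|\le1/M\}}\le g(t,v)\le M\langle t\rangle^{-\theta}\varpi_t(v)^{-q}. \tag{$\mathrm H_M$}
$$

**Proposition 2.3.** Let $0<T\le\infty$ and $\beta\in(0,1]$. Let $S(t,v)\in[0,1]$ be any measurable function on $[0,T]\times\mathbb R^d$ that is radial in $v$ and locally Lipschitz in $t$, with $S(0,\cdot)=1$ and $S(t,0)>0$. Put $g=f_0S$, $\nu(t,v)=\nu[g(t)](v)$, and
$$
W(t,v)=\int_0^t\bigl(\nu(s,v)-\nu(s,0)\bigr)ds,\qquad \sigma(t)^{-2}=1+\tfrac{d-1}d\int_0^t\!\!\int\frac{g(s,w)}{|w|}\,dw\,ds .
$$
Suppose that on $[0,T]$
$$
\Bigl|\frac{S(t,v)}{S(t,0)}-e^{-W}\Bigr|\le\tfrac14\bigl(\sigma^\beta e^{-W/2}+\sigma^{q+1}\bigr), \tag{2.4}
$$
$$
|\partial_t\log S(t,0)+\nu(t,0)|\le\tfrac14\sigma^\beta\nu(t,0)\quad\text{a.e.} \tag{2.5}
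$$
Then $g$ satisfies $(\mathrm H_{M_0})$ on $[0,T]$. If $T=\infty$, it also satisfies (1.2) with some $\lambda\in[1/C,C]$ in place of $\lambda_0$. The constants $M_0,c,C$ depend only on $d,f_0,\beta$.

*Proof.* Use the increasing variable $\tau=-\log\sigma(t)\ge0$, and set
$$
V_\tau(y)=W(t,\sigma y),\qquad p_\tau(y)=\frac{g(t,\sigma y)}{g(t,0)},\qquad H_\tau=H[p_\tau].
$$
Let $G_\tau$ be the radial derivative of $V_\tau$. By (2.1),
$$
\partial_rW(t,r)=\int_0^t\sigma(s)H_{\tau(s)}(r/\sigma(s))\,d(\sigma(s)^{-2}).
$$
Equivalently,
$$
G_\tau(r)=\int_0^\tau2e^{-u}H_{\tau-u}(re^{-u})\,du. \tag{2.6}
$$

*Step 1: a priori bounds.* By (2.6), $G_\tau\in\mathcal C$ for $\tau>0$, so $0\le V_\tau\le|y|^2/2$. Then (2.4) gives $p_\tau\ge c$ on $\{|y|\le c\}$, and
$$
p_\tau(y)\le Cf_0(\sigma y)\bigl(e^{-V_\tau(y)/2}+\sigma^{q+1}\bigr)\le C .
$$
By (B), $H_\tau\ge c(r\wedge1)$. For $\tau\ge1$, (2.6) now gives $G_\tau\ge c(r\wedge1)$ and $V_\tau\ge c|y|-C$.

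Since $\sigma^qf_0(\sigma y)\le C(1+|y|)^{-q}$, it follows that $p_\tau\le C(1+|y|)^{-q}$ for all $\tau\ge0$. By (B) again, $H_\tau\asymp r\wedge1$. So $G_*$ and all $G_\tau$ with $\tau\ge1$ lie in one fixed $\mathcal C(c,C)$. With $\beta_1=\beta\wedge\beta_0$, (2.4) and the Hölder condition on $f_0$ give
$$
|p_\tau-e^{-V_\tau}|\le Ce^{-\beta_1\tau}(1+|y|)^{-q}\qquad(\tau\ge1). \tag{2.7}
$$

*Step 2: the shape.* For $\tau\ge1$ put $\Delta(\tau)=e^{\mathsf d(G_\tau,G_*)}-1$. This function is bounded. By (2.2), (2.7) and Lemma 2.1,
$$
e^{\mathsf d(H_\tau,H_*)}\le1+k_0\Delta(\tau)+Ce^{-\beta_1\tau}.
$$
The probability measures $\pi_r(du)=2e^{-u}H_*(re^{-u})\,du/G_*(r)$ on $(0,\infty)$ have densities at most $Ce^{-u}$. Equation (2.6) reads
$$
\frac{G_\tau(r)}{G_*(r)}=\int_0^\tau\frac{H_{\tau-u}}{H_*}(re^{-u})\,\pi_r(du).
$$
We bound this ratio directly, and its reciprocal by Jensen's inequality. The range $u>\tau-1$ contributes $O(e^{-\tau})$. We obtain
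$$
\Delta(\tau)\le k_0\sup_r\int_0^{\tau-1}\Delta(\tau-u)\,\pi_r(du)+Ce^{-\beta_1\tau/2}.
$$
Choose $\beta_2\in(0,\beta_1/2]$ with $k_0\sup_r\int e^{\beta_2u}\pi_r(du)<1$. Multiply by $e^{\beta_2\tau}$ and take suprema over bounded intervals. This gives $\Delta(\tau)\le Ce^{-\beta_2\tau}$. Together with (2.7), and Step 1 for $\tau\le1$, it yields
$$
|p_\tau-e^{-V_*}|\le C\sigma^{\beta_2}(1+|y|)^{-q}\qquad(\tau\ge0). \tag{2.8}
$$

*Step 3: the scales.* Let $Z=1/(g(t,0)\sigma^{d+1})$. Then
$$
Z\dot\tau=\tfrac{d-1}{2d}\int|y|^{-1}p_\tau,\qquad Z\nu(t,0)=\int|y|p_\tau,\qquad \dot Z=Z\bigl((d+1)\dot\tau-\partial_t\log S(t,0)\bigr).
$$
By Step 1 and (2.5), $Z\dot\tau\asymp1$ and $\dot Z\asymp1$. Hence $Z\asymp\langle t\rangle$ and $\sigma\le\langle t\rangle^{-c}$. By (2.5) and (2.8),
$$
Z\dot\tau=A_0+O(\sigma^{\beta_2}),\qquad\dot Z=L+O(\sigma^{\beta_2}).
$$
After decreasing $c$, we get
$$
Z=L\langle t\rangle\bigl(1+O(\langle t\rangle^{-c})\bigr),\qquad\dot\tau=\gamma/\langle t\rangle+O(\langle t\rangle^{-1-c}).
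$$
Thus $\sigma\asymp\langle t\rangle^{-\gamma}$. If $T=\infty$, then $\sigma=\lambda t^{-\gamma}(1+O(t^{-c}))$ for some $\lambda\asymp1$. Both conclusions now follow from $g(t,v)=Z^{-1}\sigma^{-d-1}p_\tau(v/\sigma)$, since $\Phi$ and $\nabla\Phi$ decay exponentially. ∎

**Proof of Theorem 1.** For $S=\exp(-\int_0^t\nu[f])$, the left sides of (2.4) and (2.5) vanish. Apply Proposition 2.3 and Lemma 2.2. ∎

## 3. The particle system

### 3.1 Standard tools

We use the multivariate Mecke formula [12, Ch. 4]: for $g\ge0$,
$$
\mathbb E\sum_{a_1,\dots,a_k\in\eta\ \text{distinct}}g(a_1,\dots,a_k;\eta\setminus\{a_1,\dots,a_k\})=\int\mathbb E\,g(a_1,\dots,a_k;\eta)\,d\mu^{\otimes k}.
$$
Write $D_aF=F(\eta+a)-F(\eta)$, where $\eta+a=\eta\cup\{a\}$. For $F\in L^2$, the Poincaré inequality [12, Ch. 18] states that $\operatorname{Var}F\le\int\mathbb E|D_aF|^2\mu(da)$.

If $F$ is a bounded function of $\eta\cap U$, with $\mu(U)<\infty$, then for $p\ge2$
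$$
\mathbb E|F-\mathbb EF|^p\le C_p\,(1+\mu(U))^{p/2-1}\int_U\mathbb E|D_aF|^p\,\mu(da). \tag{3.1}
$$
To see this, give the points independent uniform labels in $[0,1]$ and reveal them in order. By the Clark–Ocone formula [11], $F-\mathbb EF$ is the compensated Poisson integral of a predictable conditional expectation $h$ of $D_aF$. Kunita's inequality [2, Thm. 4.4.23] bounds its $p$-th moment by $C_p\mathbb E[(\int h^2)^{p/2}+\int|h|^p]$. Hölder's and Jensen's inequalities then give (3.1).

Finally, Rosenthal's inequality [17] states that independent $Y_i\ge0$ satisfy
$$
\Bigl\|\sum Y_i\Bigr\|_p\le C_p\Bigl(\sum\mathbb EY_i+\bigl(\textstyle\sum\mathbb EY_i^p\bigr)^{1/p}\Bigr).
$$

### 3.2 Lines and locality

A *line* is a point $z=(x,v)$, with trajectory $z(t)=x+tv$ and velocity $v_z=v$. It *starts* at $x$. A *particle* is a line belonging to the configuration. Let $\ell_{t,x}(w)=(x-tw,w)$ be the line with velocity $w$ that passes through $x$ at time $t$.

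The contact time $t_{zy}$ is the first time at which $|z(t)-y(t)|\le\varepsilon$. We set $t_{zy}=\infty$ if there is no such time or if $|z(0)-y(0)|\le\varepsilon$. Almost surely, the finite contact times of distinct pairs of particles are distinct.

The usual collision-cylinder change of variables gives, for $I\subset(0,\infty)$,
$$
\int_{\{t_{zy}\in I\}}g(y)\,\mu(dy)=\int_I\mathcal F_{s,z}(g)\,ds, \tag{3.2}
$$
where
$$
\mathcal F_{s,z}(g)=\frac1\kappa\int_{\mathbb S^{d-1}}\int_{\mathbb R^d}\bigl((v_z-w)\cdot\omega\bigr)_+\,g\bigl(\ell_{s,z(s)+\varepsilon\omega}(w)\bigr)f_0(w)\,dw\,d\omega .
$$
Note that $\int(u\cdot\omega)_+\,d\omega=\kappa|u|$.

A *backward chain* from $z$ before time $r$ is a sequence of distinct particles $a_1,\dots,a_k$ with
$$
r\ge t_{za_1}>t_{a_1a_2}>\dots>t_{a_{k-1}a_k}.
$$
The members of such chains are the *ancestors* of $z$ before time $r$.

**Lemma 3.1.** Let $\delta\in(0,1)$, $N\ge1/\varepsilon$, $1\le r\le N$, and $z=(x,v)$ with $|v|\le N^\delta$. For every $D$, with probability at least $1-C_{\delta,D}N^{-D}$, all ancestors of $z$ before time $r$ start in $B(x,N^{2\delta}r)$.

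*Proof.* We may assume that $N$ is large. Put $u=N^\delta$, $R=u^2r$ and $k=\lceil R/4\rceil$. Call a particle slow if its speed is at most $u$.

The expected number of particles that are not slow and visit $B(x,R)$ by time $r$ is at most
$$
CN^{d-1}\int_{|w|>u}(R+r|w|)^df_0(w)\,dw=O(N^{-D}).
$$
By Mecke and (3.2), the expected number of backward chains of $k$ slow particles is at most $(Cur)^k/k!=O(N^{-D})$.

Suppose that neither exists, and follow a backward chain. If $a_1,\dots,a_{j-1}$ are slow, then $j\le k$. At its contact with the preceding line, $a_j$ is then within distance $2ur+k\varepsilon<R-ur$ of $x$. So $a_j$ is slow and starts in $B(x,R)$. The claim follows by induction. ∎

Letting $N\to\infty$ and using Mecke, we see that almost surely every particle has finitely many ancestors before any given time. The dynamics is therefore uniquely defined, by resolving the finitely many relevant contacts in chronological order. We write $\zeta(a)$ for the lifetime of $a$, so that $a$ is alive on $[0,\zeta(a))$.

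### 3.3 Test lines and added particles

For any line $z$, define
$$
X_t(z)=X_t(z;\eta)=\mathbf 1\{\text{there is no }a\in\eta\text{ with }t_{za}\le t\wedge\zeta(a)\}.
$$
The test line $z$ does not act on the particles. The variable $X_t(z)$ is nonincreasing in $t$ and equals $1$ for $t\le0$. It is unchanged if we delete particles that are not ancestors of $z$ before time $t$.

A particle influences the others only at the moment when it dies. So $z$, when added to $\eta$, is alive at time $t$ exactly when $X_t(z;\eta)=1$. Hence $S(t,v)=\mathbb EX_t(x,v)$, and this is radial in $v$. For the same reason we have:

**(Removal)** Delete some particles that are alive at time $t$, and some pairs that have annihilated each other by time $t$. This does not change the evolution of the other particles on $[0,t]$. For $s\le t$, the deletion can only increase $X_s(z)$. Each deleted particle $a$ that was alive at time $s$ has $X_s(a)=1$ in the remaining configuration.

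A particle $a$ is the first to hit $z$ exactly when, in $\eta\setminus\{a\}$, neither $z$ nor $a$ is hit before $t_{za}<\infty$. Mecke and (3.2) therefore give, for $z=(x,v)$,
$$
\partial_tS(t,v)=-\mathbb E\bigl[X_t(z)\,\mathcal F_{t,z}(X_t)\bigr],\qquad\mathbb E\,\mathcal F_{t,z}(X_s)=\nu(s,v):=\nu[f_\varepsilon(s)](v). \tag{3.3}
$$
The first identity holds in integrated form, and we put $f_\varepsilon(s)=f_0$ for $s\le0$. In particular, $|\partial_tS|\le C(1+|v|)$.

**Lemma 3.2.** Compare $\eta$ and $\eta+a_0$, giving $a_0$ lifetime $0$ in $\eta$. The particles whose lifetimes differ form a finite or infinite sequence $a_0,a_1,\dots$ with increasing times $t_0=0$, $t_i=t_{a_{i-1}a_i}$. The smaller lifetime of $a_i$ is $t_i$. The larger one is $t_{i+1}$ whenever $a_{i+1}$ exists. In particular, at any time at most one particle is alive in just one of the two systems.

*Proof.* Let $a\ne a_0$ have lifetimes $t^-(a)<t^+(a)$. At time $t^-(a)$ it annihilates with some $a'$ in one system and survives in the other. So in the other system $a'$ is already dead or absent. Thus
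$$
t^-(a')<t^+(a')=t_{aa'}=t^-(a).
$$
Call $a'$ the predecessor of $a$. Successive predecessors form a backward chain. This chain is finite and can only end at $a_0$. A particle $a'$ is the predecessor of at most one particle, namely its partner at time $t^+(a')$. The claim follows. ∎

**Lemma 3.3.** For $|v|\le1$ we have $|S(t,v)-S(t,0)|\le C(\langle t\rangle/\varepsilon)^2|v|$.

*Proof.* Let $\{z,z'\}=\{(0,0),(0,v)\}$. If $X_t(z)=0$ and $X_t(z')=1$, then some particle $a$ satisfies
$$
\varepsilon-t|v|\le\min_{0\le s\le t\wedge\zeta(a)}|a(s)-z(s)|\le\varepsilon .
$$
Given the marks $(v_a,\zeta(a))$, this confines $a(0)$ to a shell around a segment of length at most $t(1+|v_a|)$. The shell has volume at most $Ct|v|\bigl(\varepsilon^{d-1}+\varepsilon^{d-2}t(1+|v_a|)\bigr)$.

The marked process is stationary in space, so its intensity is Lebesgue measure times a measure on the marks. The expected number of such particles is therefore at most $C|v|(t+t^2/\varepsilon)$. ∎

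## 4. Decay implies molecular chaos

Put
$$
b=(\theta+d/2-2)/d,
$$
which is positive by Lemma 2.2. In this section we assume that $f_\varepsilon$ satisfies the upper bound in $(\mathrm H_M)$ on $[0,T]$, and that $\varepsilon^b\le1/4$. We fix $t\in(0,T]$ and set
$$
N=\langle t\rangle/\varepsilon .
$$
Constants may depend on $d,f_0,M$ and on auxiliary exponents, but never on $\varepsilon,t,T$.

**Proposition 4.1.** For every $D$, all $v$ and almost every $t\le T$,
$$
|\partial_tS(t,v)+\nu(t,v)S(t,v)|\le C_D\,N^{-b/2}\,\frac{\varpi_t(v)}{\langle t\rangle}\,\bigl(S(t,v)+N^{-D}\bigr).
$$

We borrow a notation from random matrix theory [6]. For deterministic $A>0$, write $Y\prec A$ if $\|Y\|_p\le C_{p,\delta}N^\delta A$ for all $p<\infty$ and $\delta>0$, uniformly in all other parameters. Call a quantity *negligible* if it is $O(N^{-D})$ for every $D$.

By Minkowski's inequality, $\prec$ is preserved under integration. If $Y\prec A$, Markov's inequality shows that $A^{-1}\|Y\mathbf 1_{\{|Y|>N^\delta A\}}\|_p$ is negligible. This gives two rules, in which $X$ denotes any random variable or field with values in $[0,1]$.

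**(R1)** If $Y\prec A$, then $\mathbb E[X|Y|]\le N^\delta A\,(\mathbb EX+C_{\delta,D}N^{-D})$.

**(R2)** Let $m$ be a deterministic measure. If $Y(y)\prec A(y)$ uniformly in $y$, $\int XA\,dm\prec B$, and $\int A\,dm\le N^CB$, then $\int XY\,dm\prec B$.

We will also use
$$
|v-w|\le\langle s\rangle^{-\gamma}\varpi_s(v)\varpi_s(w). \tag{4.1}
$$

### 4.1 From means to upper bounds

For a cube $Q\subset\mathbb R^d$, let $\int_Q$ denote an integral over the lines that start in $Q$.

**Lemma 4.2.** Let $0\le s\le t$ and $A\ge N^{-C}$. Let $m$ be a deterministic measure on lines whose velocity marginal is at most $N^C(1+|w|)^2f_0(w)\,dw$. Suppose that
$$
\mathbb E\int_QX_{r-1}\,dm\le A
$$
for every $r\in[1,\langle s\rangle]$ and every cube $Q$ of side $r$. Then $\int_QX_s\,dm\prec A$ for every cube $Q$ of side $\langle s\rangle$.

*Proof.* Fix integers $p\ge n\ge2$ and put $\delta=n^{-2}$. Discard the lines of speed greater than $N^\delta$, whose total mass is negligible. For $0\le j\le n$ put $r_j=\langle s\rangle^{j/n}$ and
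$$
K_j=\sup_{Q\text{ of side }r_j}\Bigl\|\int_QX_{r_j-1}\,dm\Bigr\|_p .
$$
Since $X_0=1$, we have $K_0\le A$.

Cover a cube of side $r_{j+1}$ by at most $CN^{d/n}$ grid cubes of side $r_j$, and use $X_{r_{j+1}-1}\le X_{r_j-1}$. For each small cube, compute its integral using only the particles that start within distance $N^{2\delta}r_j$ of it. By Lemma 3.1, the resulting error is negligible in $L^p$.

These localized integrals split into at most $CN^{2\delta d}$ classes, each consisting of independent variables. Rosenthal's inequality gives
$$
K_{j+1}\le CN^{2\delta d}\bigl(N^{d/n}A+N^{d/(np)}K_j\bigr).
$$
After $n$ steps, $K_n\le CN^{2d/n+d/p+d/n}A\le CN^{4d/n}A$. Since $n$ and $p\ge n$ are arbitrary, the lemma follows. ∎

**Lemma 4.3.** Let $0\le s\le t$, $s\le t'\le4\langle s\rangle$, $x\in\mathbb R^d$ and $y_w=\ell_{t',x}(w)$. Then
$$
\int\varpi_s(w)^2X_s(y_w)f_0(w)\,dw\prec\langle s\rangle^{\gamma-\xi}. \tag{4.2}
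$$
If $\Gamma$ is a tube of radius $\rho\ge1/N$ around a straight line in velocity space, then
$$
\int_\Gamma\varpi_s(w)^2X_s(y_w)f_0(w)\,dw\prec\rho^{d-1}\langle s\rangle^{-\theta}. \tag{4.3}
$$

*Proof.* For $s\le1$, use $X_s\le1$. Let $s>1$, and let $m$ be the image under $w\mapsto y_w$ of $\varpi_s^2f_0\,dw$, or of its restriction to $\Gamma$.

Take $1\le r\le\langle s\rangle$ and put $u=r/\langle s\rangle\le1$. If $y_w$ starts in a given cube of side $r$, then $w$ lies in a cube of side $r/t'\le2u$. By $(\mathrm H_M)$ and $\theta+2\gamma=1-(d-1)\gamma$,
$$
\varpi_s(w)^2f_0(w)\,\mathbb EX_{r-1}(y_w)\le M\langle s\rangle^{-\theta}\,u^{(d-1)\gamma-1}\,(1+r^\gamma|w|)^{-d-1}.
$$
The integral of the right side over a slab of width $2u$ is at most
$$
C\langle s\rangle^{-\theta}(u/r)^{(d-1)\gamma}=C\langle s\rangle^{\gamma-\xi}.
$$
The intersection of $\Gamma$ with a cube of side $2u$ has volume at most $C\rho^{d-1}u$. The integral over this intersection is therefore at most $C\rho^{d-1}\langle s\rangle^{-\theta}$.

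So Lemma 4.2 applies in both cases. For any $\delta>0$, all but a negligible mass of the lines start in $CN^{\delta d}$ cubes of side $\langle s\rangle$. Sum over these cubes. ∎

### 4.2 There are no long chains of contacts

Fix $\delta\in(0,1)$. Partition $(0,t]$ into consecutive *windows* $I=(s,s']$, with $s'=t\wedge(s+N^{-\delta}\langle s\rangle^\xi)$. Every window but the last increases $\langle s\rangle^\gamma$ by at least $cN^{-\delta}$. So there are at most $CN^\delta\langle t\rangle^\gamma$ windows.

Fix $x\in\mathbb R^d$, and let $\mathcal R$ be the set of lines that visit $B(x,2N^2)$ during $[0,t]$.

**Lemma 4.4.** For every $D$ there is $k=k(d,\delta,D)$ such that the following holds with probability $1-O(N^{-D})$. For no window $I=(s,s']$ are there distinct particles $a_0\in\mathcal R,a_1,\dots,a_k$, all alive at time $s$, with $t_{a_{i-1}a_i}\in I$ for $1\le i\le k$.

*Proof.* Fix a window and define
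$$
Y_0(z)=\varpi_s(v_z),\qquad Y_{j+1}(z)=\int_{\{t_{zy}\in I\}}X_s(y)Y_j(y)\,\mu(dy).
$$
By (3.2), (4.1) and (4.2),
$$
Y_1(z)\prec|I|\langle s\rangle^{-\xi}\varpi_s(v_z)\le N^{-\delta}\varpi_s(v_z).
$$
By (R2) and induction, $Y_k(z)\prec N^{-k\delta}\varpi_s(v_z)$.

By (Removal) and Mecke, the expected number of chains in this window is at most
$$
\int_{\mathcal R}\mathbb EY_k\,d\mu\le C_kN^{C'-k\delta},
$$
where $C'$ depends only on $d$. Sum over the windows and take $k$ large. ∎

### 4.3 Concentration

Put $h=N^{-b}\langle t\rangle\le\langle t\rangle/4$.

**Lemma 4.5.** Let $t'\in[t-h,t]$, $s=t'-h$, $x\in\mathbb R^d$, and let $\varphi$ be deterministic with $|\varphi|\le\varpi_t^2$. Put $y_w=\ell_{t',x}(w)$ and
$$
F=\int\varphi(w)X_s(y_w)f_0(w)\,dw .
$$
Then $|\mathbb EF|\le C\langle t\rangle^{-\xi}$ and $F-\mathbb EF\prec N^{-b}\langle t\rangle^{-\xi}$.

*Proof.* If $s\le0$, then $t\le1$ and $F$ is deterministic, so the claim is clear. Let $s>0$. Then $\langle s\rangle\ge\langle t\rangle/2$, and the bound on $\mathbb EF$ follows from $(\mathrm H_M)$.

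Fix $\delta\in(0,1)$ and $p\ge2$. At negligible cost, restrict the integral to $|w|\le N^\delta$. Let $U$ be the set of lines that start in $B(x,2N^{2\delta}\langle t\rangle)$. Then
$$
1+\mu(U)\le CN^{2\delta d}\varepsilon^{1-d}\langle t\rangle^d .
$$
By Lemma 3.1, $F(\eta)-F(\eta\cap U)$ is negligible in $L^p$. By independence, so is $\mathbb E[F\mid\eta\setminus U]-\mathbb EF$. We will apply (3.1) conditionally on $\eta\setminus U$.

*Good configurations.* Fix a large $D$, and let $k$ be given by Lemma 4.4. Call a configuration *good* if it satisfies the conclusion of that lemma and if, for every tube $\Gamma$ of radius $\varepsilon/h$,
$$
\int_{\Gamma\cap\{|w|\le N^\delta\}}\varpi_t(w)^2X_s(y_w)f_0(w)\,dw\le N^\delta(\varepsilon/h)^{d-1}\langle t\rangle^{-\theta}. \tag{4.4}
$$
Since $\varepsilon/h\ge1/N$, each of these truncated tubes lies in one of $N^C$ fixed tubes of radius $2\varepsilon/h$. By (4.3) and Lemma 4.4, $\eta$ is bad with probability $O(N^{-D})$. By Mecke and Cauchy–Schwarz,
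$$
\int_U\mathbb P(\eta+a\text{ is bad})\,\mu(da)=\mathbb E\bigl[\#(\eta\cap U)\,\mathbf 1_{\{\eta\text{ is bad}\}}\bigr]\le C(1+\mu(U))N^{-D/2}.
$$

*The effect of one particle.* Suppose that $\eta$ and $\eta+a_0$ are both good. Let $a_i,t_i$ be as in Lemma 3.2. If $X_s(y_w)$ differs between the two systems, then $y_w$ is in contact, at some time $u\le s$, with some $a_i$ such that $t_i\le s$. This $a_i$ belongs to $\mathcal R$.

For each window $I$, at most $k$ indices $i\ge1$ satisfy $t_i\in I$ and $a_i\in\mathcal R$. Indeed, if there were more and $i$ were the first, then $a_i,\dots,a_{i+k}$ would be a chain in $\eta$ of the kind excluded by Lemma 4.4. So at most $CN^\delta\langle t\rangle^\gamma$ of the particles $a_i$ are involved.

If $y_w$ is in contact with a line $a$ at a time $u\le s=t'-h$, then
$$
\Bigl|w-v_a-\frac{x-a(t')}{t'-u}\Bigr|\le\frac\varepsilon h .
$$
Thus $w$ lies in a tube of radius $\varepsilon/h$ determined by $a$. On each such tube, bound $|D_{a_0}X_s(y_w)|$ by $X_s(y_w;\eta)+X_s(y_w;\eta+a_0)$ and use (4.4). This gives
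$$
|D_{a_0}F|\le\Lambda:=CN^{2\delta}\langle t\rangle^{\gamma-\theta}(\varepsilon/h)^{d-1}.
$$

*Conclusion.* We always have $|F|\le CN^2$. For $D$ large in terms of $p$ and $d$, it follows that
$$
\int_U\mathbb E|D_aF|^p\mu(da)\le C(1+\mu(U))\Lambda^p .
$$
Hence (3.1) gives
$$
\|F-\mathbb EF\|_p\le C(1+\mu(U))^{1/2}\Lambda\le CN^{(d+2)\delta}\,N^{(d-1)b}\,\varepsilon^{(d-1)/2}\,\langle t\rangle^{1-d/2+\gamma-\theta}.
$$
The last exponent equals $-\xi-db$, and $(d-1)/2\ge db$. The right side is therefore at most $CN^{(d+2)\delta}N^{-b}\langle t\rangle^{-\xi}$. Since $\delta$ and $p$ are arbitrary, the lemma follows. ∎

### 4.4 Proof of Proposition 4.1

Write $\bar X=X_{t-h}$, $I=((t-h)_+,t]$, and $\varpi(y)=\varpi_t(v_y)$. Fix $z$ with velocity $v$ and put
$$
A=N^{-b}\varpi(z)/\langle t\rangle .
$$
Apply Lemma 4.5 for each $\omega$ in the definition of $\mathcal F$, using (4.1) and $\xi+\gamma=1$. This gives
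$$
\mathcal F_{t,z}(\bar X)-\nu(t-h,v)\prec A. \tag{4.5}
$$
For $t'\in I$ we have $\bar X\le X_{t'-h}$. So the same lemma gives, for every line $y$,
$$
\mathcal F_{t',y}(\varpi\bar X)\prec\varpi(y)/\langle t\rangle. \tag{4.6}
$$

It remains to remove the delay $h$. Define
$$
Y(a)=\int_{\{t_{aa'}\in I\}}\bar X(a')\,\mu(da'),\qquad Y'(y)=\int_{\{t_{ya}\in I\}}\bar X(a)\bigl(1+Y(a)\bigr)\mu(da),\qquad\Xi=\mathcal F_{t,z}(\bar XY').
$$
By (3.2), (4.6) and (R2), we obtain successively
$$
1+Y(a)\prec\varpi(a),\qquad Y'(y)\prec N^{-b}\varpi(y),\qquad\Xi\prec A .
$$

Let $\chi$ be either $1$ or $X_t(z)$. Suppose that $\chi=1$, $\bar X(y)=1$ and $X_t(y)=0$. Then some particle $a$ hits $y$ during $I$. Either $a$ is alive at time $t$, or it annihilates with some $a'$ during $I$. Delete $a$ in the first case, and both $a$ and $a'$ in the second.

By (Removal), the remaining configuration has $\chi=\bar X(y)=\bar X(a)=1$. In the second case it also has $\bar X(a')=1$. The Mecke formula therefore gives
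$$
\mathbb E\bigl[\chi(\bar X(y)-X_t(y))\bigr]\le\mathbb E\bigl[\chi\bar X(y)Y'(y)\bigr].
$$
Integrating in $y$, we get
$$
0\le\mathbb E\bigl[\chi\,\mathcal F_{t,z}(\bar X-X_t)\bigr]\le\mathbb E[\chi\,\Xi]. \tag{4.7}
$$

For $\chi=1$, this gives $|\nu(t-h,v)-\nu(t,v)|\le CN^{b/2}A$. For $\chi=X_t(z)$, combine (4.7) with (3.3), (4.5) and (R1) to get
$$
|\partial_tS+\nu(t-h,v)S|\le C_DN^{b/2}A\,(S+N^{-D}).
$$
These two bounds prove the proposition. ∎

## 5. Proof of Theorem 2

### 5.1 The particle system satisfies the hypotheses of Proposition 2.3

**Lemma 5.1.** There is $\beta>0$, depending only on $d$, with the following property. For each $M$ there is $\varepsilon_0=\varepsilon_0(d,f_0,M)>0$ such that, if $\varepsilon\le\varepsilon_0$ and $f_\varepsilon$ satisfies $(\mathrm H_M)$ on $[0,T]$, then $S$ satisfies (2.4) and (2.5) on $[0,T]$.

*Proof.* Constants may depend on $M$, and $\varepsilon$ is taken small in terms of them. Write $N_t=\langle t\rangle/\varepsilon$.

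By symmetry and convexity, $\nu(t,v)\ge\max\{\nu(t,0),\,n_\varepsilon(t)|v|\}$. Also $\nu(t,v)\le\nu(t,0)+n_\varepsilon(t)|v|$. So $W\ge0$, and $(\mathrm H_M)$ gives
$$
\nu(t,v)\asymp\frac{\varpi_t(v)}{\langle t\rangle},\qquad\sigma(t)\asymp\langle t\rangle^{-\gamma},\qquad c(\langle t\rangle^\gamma-1)|v|-C\le W(t,v)\le C\langle t\rangle^\gamma|v|. \tag{5.1}
$$
For the lower bound on $W$, integrate over $[t/2,t]$.

Put $b_1=\min(b/4,\gamma/2)$ and $D=q+2$. By Proposition 4.1 and (5.1),
$$
|\partial_tS+\nu S|\le\tfrac12N_t^{-b_1}\,\nu\,(S+N_t^{-D}). \tag{5.2}
$$
In particular,
$$
|\partial_t\log S+\nu|\le N_t^{-b_1}\nu\le\nu/2\qquad\text{wherever }S\ge N_t^{-D}. \tag{5.3}
$$
By $(\mathrm H_M)$, $S(t,0)\ge1/N_t$. So (5.3) always applies at $v=0$, and $\int_0^t\nu(s,0)\,ds\le2\log N_t$.

Fix $v$. Let $t_v$ be the first time in $[0,T]$ at which $S(t,v)=N_t^{-D}$, with $t_v=\infty$ if there is none.

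*Times $t\ge t_v$.* At $t=t_v$, (5.3) gives $D\log N_t\le2W+4\log N_t$. Hence $W\ge\log N_t$ at that time. By (5.1), $\varpi_t(v)\ge c\log(1/\varepsilon)$ for all $t\ge t_v$, and so
$$
\nu(t,v)-\nu(t,0)\ge2D/\langle t\rangle\qquad(t\ge t_v).
$$
Therefore $W\ge\log N_t$ for all $t\ge t_v$. Also $S\le N_t^{-D}$ for all $t\ge t_v$, since by (5.3) the function $N_t^DS$ is nonincreasing on any interval where it exceeds $1$. Thus
$$
\Bigl|\frac{S(t,v)}{S(t,0)}-e^{-W}\Bigr|\le N_t^{-q-1}+N_t^{-1/2}e^{-W/2}. \tag{5.4}
$$

*Times $t<t_v$.* Put
$$
E(t)=\log\frac{S(t,v)}{S(t,0)}+W(t,v),
$$
so that $E(0)=0$. By (5.1) and (5.3), $|\dot E|\le CN_t^{-b_1}\varpi_t(v)/\langle t\rangle$. Since $b_1<\gamma$, for $0\le s\le t$ we get
$$
|E(t)|\le|E(s)|+CN_s^{-b_1}+CN_t^{-b_1}\bigl(1+W(t,v)\bigr). \tag{5.5}
$$
Put $b_2=\gamma/(D+5)$ and $\beta=b_1b_2$. We claim that
$$
|E(t)|\le CN_t^{-\beta}\bigl(1+W(t,v)\bigr). \tag{5.6}
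$$
If $N_t^{b_2}\le1/\varepsilon$, or if $N_t^{b_2}\le1+W(t,v)$, this follows from (5.5) with $s=0$.

Otherwise $\langle t\rangle>N_t^{1-b_2}\ge2$, and (5.1) gives $|v|\le CN_t^{2b_2-\gamma}\le1$. Choose $s\in(0,t)$ with $N_s=N_t^{b_2}$. Both $S(s,v)$ and $S(s,0)$ are at least $N_s^{-D}$. By Lemma 3.3 and (5.1),
$$
|E(s)|\le CN_s^{D+2}|v|\le CN_t^{(D+4)b_2-\gamma}=CN_t^{-b_2}.
$$
Now (5.5) gives (5.6) in this case too.

For small $\varepsilon$, (5.6) implies
$$
\Bigl|\frac{S(t,v)}{S(t,0)}-e^{-W}\Bigr|\le|E|\,e^{|E|-W}\le CN_t^{-\beta}e^{-W/2}. \tag{5.7}
$$

Finally, $1/N_t\le C\varepsilon\sigma(t)$. So for small $\varepsilon$, (5.4) and (5.7) give (2.4), and (5.3) at $v=0$ gives (2.5). ∎

### 5.2 Closing the argument

Take $\beta$ from Lemma 5.1 and then $M_0$ from Proposition 2.3. Enlarge $M_0$ if necessary so that $(\mathrm H_{M_0})$ holds at $t=0$. Let $\varepsilon\le\varepsilon_0(d,f_0,2M_0)$.

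The set of $T\ge0$ such that $f_\varepsilon$ satisfies $(\mathrm H_{M_0})$ on $[0,T]$ is nonempty and closed. Let $T$ belong to it. The function $f_\varepsilon$ is nonincreasing in time, and is Lipschitz in time uniformly for bounded $v$. Hence $(\mathrm H_{2M_0})$ holds on a slightly longer interval. By Lemma 5.1 and Proposition 2.3, $(\mathrm H_{M_0})$ holds on that longer interval too.

Therefore $(\mathrm H_{M_0})$, (2.4), (2.5) and (5.2) hold for all times. Proposition 2.3 with $T=\infty$ gives **(b)**, apart from the estimate on $\lambda_\varepsilon-\lambda_0$, which is proved below.

**Proof of (c).** Let $\mathcal E=\partial_tf_\varepsilon+\nu[f_\varepsilon]f_\varepsilon$. Multiplying (5.2) by $f_0$ and integrating gives
$$
\|\mathcal E(t)\|_{L^1}\le CN_t^{-b_1}\langle t\rangle^{-1-\xi}.
$$
By $(\mathrm H_{M_0})$, $\|\nu[f_\varepsilon]f_\varepsilon\|_{L^1}\asymp\langle t\rangle^{-1-\xi}$. This proves (c).

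**Proof of (a).** Put $u=f_\varepsilon-f$ and $\bar f=(f_\varepsilon+f)/2$. Then $\partial_tu=-u\,\nu[\bar f]-\bar f\,\nu[u]+\mathcal E$. By the symmetry of the kernel,
$$
\frac d{dt}\|u\|_{L^1}\le-\int|u|\,\nu[\bar f]+\int\bar f\,\nu[|u|]+\|\mathcal E\|_{L^1}=\|\mathcal E\|_{L^1}.
$$
So $\|u(t)\|_{L^1}\le C\varepsilon^{b_1}$ for all $t$. Since $\|f(t)\|_{L^1}\asymp\langle t\rangle^{-\xi}$, this proves (a) for $t\le t_*:=\varepsilon^{-b_1/2}$.

The quantity $t^\xi\|F_{\lambda_\varepsilon}(t)-F_{\lambda_0}(t)\|_{L^1}$ does not depend on $t$. Evaluate it at $t_*$, using (1.2) for both $f$ and $f_\varepsilon$. This shows that it is $O(\varepsilon^c)$. Using (1.2) again gives (a) for $t\ge t_*$.

Since $\|F_\lambda(1)\|_{L^1}=\lambda^{-1}\|\Phi\|_{L^1}$, we also get $\lambda_\varepsilon=\lambda_0+O(\varepsilon^c)$. This completes (b).

**Proof of (d).** Let $F=\sum\varphi(v_a)$ be the sum without its prefactor. Its mean is given by the Mecke formula. By Lemma 3.2, $|D_aF|\le1$. Moreover, $D_aF=0$ unless there is a particle that is alive at time $t$ in just one of the two systems and lies in $Q$.

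There is at most one such particle. By translation invariance, the law of its displacement from $a(0)$ does not depend on $a(0)$. Integrating over $a(0)$, the Poincaré inequality gives
$$
\operatorname{Var}F\le(\kappa\varepsilon^{d-1})^{-1}\|f_0\|_{L^1}|Q| .
$$
Since $|Q|=\langle t\rangle^{d\xi}$ and $n_\varepsilon(t)\asymp\langle t\rangle^{-\xi}$, this proves (d). ∎
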